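\documentclass{amsart}
\usepackage{amssymb,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Swan}{Swan}

\begin{document}
\title{Bilinear forms with trace functions of a ratio in the Burgess range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a power-saving bound for $\sum\alpha_m\beta_nK(n/m)$, with arbitrary coefficients, as soon as both variables have size at least $p^{1/4+\kappa}$. Here $K$ is any geometrically irreducible trace function modulo $p$ that is not of Kummer type, an exception which is necessary. For variables of equal size, the previous general exponent was $3/8$, under a hypothesis on the monodromy group. We also show that character sums of forms in $\nu$ variables, with an arbitrary bounded weight on each variable, cancel over $[1,H]^\nu$ once $H\ge p^{1/2-1/(2\nu)+\kappa}$.
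\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the bilinear forms
\[ S:=\sum_{m\sim M}\sum_{n\sim N}\alpha_m\beta_nK(n\ov m), \]
where $K$ is a trace function modulo a prime $p$, $\ov m$ is the inverse of $m$ modulo $p$, and $\alpha_m,\beta_n$ are arbitrary complex numbers. Typical examples of $K$ are Kloosterman sums, traces of Frobenius in a family of elliptic curves, and characters of rational functions.

The basic problem is to improve on the trivial bound $S\ll\|\alpha\|\|\beta\|(MN)^{1/2}$ with $M$ and $N$ as small as possible. Completion requires one of them to exceed $p^{1/2}$ \cite{FKM}. Shorter ranges were reached for special families of trace functions by Friedlander and Iwaniec \cite{FI}, Fouvry and Michel \cite{FM}, and Kowalski, Michel and Sawin \cite{KMS}. The most general result is due to Fouvry, Kowalski, Michel and Sawin \cite{FKMS}. It applies to all kernels $K(m^bn^c)$ with $bc\ne0$, provided the geometric monodromy group is irreducible and not solvable, and it saves a power of $p$ when
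\begin{equation}\label{old}
M,N\ge p^{\kappa}\quad\text{and}\quad MN\ge p^{3/4+\kappa}.
\end{equation}
For $M=N$ the threshold is thus $p^{3/8}$, well above the threshold $p^{1/4}$ of Burgess \cite{Bu} for sums of a Dirichlet character.

We close this gap for the kernel $K(n\ov m)$, and we remove the solvability restriction.

{\bf Notation and conventions.}
We write $m\sim M$ for $M/2<m\le M$, and $\|\cdot\|$ for the $\ell^2$-norm. The letter $\eps$ denotes an arbitrarily small positive number, which may change from line to line.

A \emph{sheaf} $\cF$ is a middle-extension $\ell$-adic sheaf on $\PP^1_{\F_p}$, pure of weight $0$. Its conductor is the sum of its rank, its number of ramified points and its Swan conductors. Its trace function $K:\F_p\to\mathbb C$ is bounded by its rank. We call $\cF$ \emph{Kummer} if it is geometrically isomorphic to the sheaf of a multiplicative character, possibly trivial. Multiplicative characters vanish at $0$.

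Our main result is the following.

\begin{theorem}\label{main}
Let $K$ be the trace function of a geometrically irreducible sheaf $\cF$ that is not Kummer. Let $1\le M,N<p$ and $H:=\min\{M,N\}$. For every integer $r\ge2$,
\[ S\ll p^\eps\|\alpha\|\|\beta\|(MN)^{1/2}\Big(H^{-\frac1{2r}}p^{\frac{r+1}{8r^2}}+p^{-\frac1{8r}}\Big). \]
The implied constant depends only on $r$, $\eps$ and the conductor of $\cF$.
\end{theorem}

The first term in parentheses is the square root of the saving in Burgess's inequality. For $H=p^{1/4+\kappa}$ it equals $p^{-\kappa/(2r)+1/(8r^2)}$, which is a power saving when $r>1/(4\kappa)$. For $H=p^{1/2}$, the choice $r=2$ saves $p^{1/32}$. If $M,N\le p^{1/2}$, then \eqref{old} forces $H\ge p^{1/4+\kappa}$, so in this region our range contains the earlier one. Kummer sheaves have to be excluded, since $\chi(n\ov m)$ can be absorbed into the coefficients.

Cut $[1,H]^2$ into dyadic boxes and bound trivially those with a side shorter than $Hp^{-\kappa/2}$. For $|\alpha_m|,|\beta_n|\le1$, Theorem \ref{main} then gives
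\begin{equation}\label{qual}
\sum_{m,n\le H}\alpha_m\beta_nK(n\ov m)\ll H^2p^{-\delta}\qquad(p^{1/4+\kappa}\le H<p),
\end{equation}
where $\delta>0$ depends only on $\kappa$.

For multiplicative characters the argument extends to any number of variables.

\begin{theorem}\label{forms}
Given $\nu\ge2$ and $\kappa>0$, there is $\delta>0$ with the following property. Let $\chi$ be a character modulo $p$, and let $F\in\F_p[x_1,\dots,x_\nu]$ be a nonzero form of degree at most $e$. Suppose that some irreducible factor of $F$ over $\ov\F_p$ involves at least two variables and has multiplicity not divisible by $\ord\chi$. If $p^{1/2-1/(2\nu)+\kappa}\le H<p$ and $|\alpha_i|\le1$, then
\[ \sum_{1\le x_1,\dots,x_\nu\le H}\alpha_1(x_1)\cdots\alpha_\nu(x_\nu)\chi(F(x))\ll_{\nu,e,\kappa}H^\nu p^{-\delta}. \]
\end{theorem}

The hypothesis on $F$ is again necessary. For general forms and no weights, Pierce and Xu \cite{PX} obtained the threshold $1/2-1/(2(\nu+1))$. Theorem \ref{forms} lowers it in every dimension for cubes at the origin, and it allows the variables to be restricted to primes, for example. The exponent $1/4$ is known for special classes of forms \cite{Ch,BCh,Chu}.

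Both theorems use the invariance of the kernel under simultaneous dilation of the variables. Unlike \cite{FKMS}, they say nothing about $K(mn)$. Unlike \cite{PX}, they do not apply to boxes in arbitrary position.

\subsection*{Outline of the proof}
The proof has two main ingredients. The first is an inequality valid for any bounded kernel. It comes from the amplifier and the divisor switch that Duke, Friedlander and Iwaniec \cite{DFI} introduced for Kloosterman fractions (see also \cite{BC}).

Let $\cA$ be the set of pairs $a=(a_1,a_2)$ of distinct primes in $(L,2L]$. For a kernel $f(m,n)\ll1$ defined for $m\sim M$ and $n\in\Z$, an integer $d\ge1$ and $t\in\mathbb R^2$, put
\[ W_{d,t}(m_1,m_2):=\sum_{\substack{a\in\cA,\ n\in\Z\\ a_1m_1-a_2m_2=dn}}a_1^{it_1}a_2^{it_2}f(m_1,n)\ov{f(m_2,n)}. \]

\begin{proposition}\label{amp}
Let $1\le M,N\le p$, $2\le L\le p$ and $D:=LM/N$. There are positive measures $\mu_d$ on $\mathbb R^2$ of mass $O(1)$, depending only on $d,L,M,N$, such that
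\begin{multline*}
\Big|\sum_{m\sim M}\sum_{n\sim N}\alpha_m\beta_nf(m,n)\Big|^2\ll p^\eps\|\alpha\|^2\|\beta\|^2MN\Big(\frac1L+\frac1D\Big)\\
+p^\eps\|\beta\|^2\frac N{L^2}\sum_{d\le8D}\int\sum_{m_1,m_2\sim M}|\alpha_{m_1}\alpha_{m_2}W_{d,t}(m_1,m_2)|\,d\mu_d(t).
\end{multline*}
\end{proposition}

Take $f(m,n)=K(n\ov m)$ and $p\nmid d$. Put $s:=m_1\ov{m_2}$ and $\lambda:=(a_1\ov d,a_2\ov d)$. The product of kernels in $W_{d,t}$ is then
\[ \Phi_\lambda(s):=K(\lambda_1-\lambda_2/s)\ov{K(\lambda_1s-\lambda_2)}. \]
So the two long variables $m_1,m_2$ enter modulo $p$ through a single residue $s$. This residue takes almost $H^2$ values, which exceeds $p^{1/2}$ when $H>p^{1/4+\kappa}$. We can therefore complete the sum over $s$ by H\"older's inequality, as in Burgess's method.

The second ingredient bounds the moments that result.

\begin{proposition}\label{mom}
Let $\cF$ be geometrically irreducible. Suppose either that $\cF$ is ramified at a point $\sigma\in\ov\F_p^\times$, or that it is wildly ramified at $\sigma=0$. Let $\Lambda\subset(\F_p^\times)^2$ be a set whose elements have distinct slopes $\lambda_2/\lambda_1$ and satisfy $\lambda_1-\lambda_2\ne\sigma$. If $|c_\lambda|\le1$, then
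\[ \sum_{s\in\F_p^\times}\Big|\sum_{\lambda\in\Lambda}c_\lambda\Phi_\lambda(s)\Big|^{2r}\ll p|\Lambda|^r+p^{1/2}|\Lambda|^{2r}. \]
The implied constant depends only on $r$ and the conductor.
\end{proposition}

Only complete sums in one variable occur here, and their cancellation can be read off from local ramification. This is why no global information on the monodromy group is needed beyond irreducibility.

\subsection*{Equidistribution over ratios of small integers}
For $b\in\F_p^\times$, write
\[ \sum_{x\in\F_p^\times}\exp\big(2\pi i(bx+\ov x)/p\big)=2\sqrt p\cos\theta_b,\qquad\theta_b\in[0,\pi]. \]

\begin{corollary}
For each $\kappa>0$ there is $\delta'>0$ such that the following holds. Let $p^{1/4+\kappa}\le H<p$, and let $\mathcal M,\mathcal N$ be sets of integers in $[1,H]$ with $|\mathcal M||\mathcal N|\ge H^2p^{-\delta'}$. As $p\to\infty$, the angles $\theta_{n\ov m}$ with $(m,n)\in\mathcal M\times\mathcal N$ become equidistributed for the measure $\frac2\pi\sin^2\theta\,d\theta$.
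\end{corollary}

Indeed, for $j\ge1$ the $j$th symmetric power of the Kloosterman sheaf is geometrically irreducible of rank $j+1$, with conductor bounded in terms of $j$ \cite{Ka}. Weyl's criterion and \eqref{qual} give the corollary with $\delta'=\delta/2$.

\section{Proofs of the Main Theorems}

We deduce both theorems from the two propositions and three further lemmas, all proved in \S3. Throughout, $p$ may be assumed large.

\subsection{Choice of parameters}
In Theorem \ref{main} we may assume $H\ge p^{(r+1)/(4r)}$, since the bound is trivial otherwise.

A geometrically irreducible sheaf that is lisse on $\mathbb G_m$ and tame at $0$ and $\infty$ is Kummer. Exchanging $m$ and $n$ replaces $\cF$ by its pullback under $x\mapsto1/x$. We may therefore assume that $\cF$ satisfies the hypothesis of Proposition \ref{mom} for some $\sigma$.

Put
\[ B_0:=p^{1/(2r)},\qquad L:=B_0\max\Big\{\frac MN,\frac NM\Big\},\qquad\Delta:=\Big(\frac{B_0p^{1/2}}{H^2}+p^{-1/2}\Big)^{1/(2r)}. \]
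With $D=LM/N$ we have
\begin{equation}\label{par}
B_0\le L\le p^{7/8},\qquad D\ge B_0,\qquad\frac{L^2}D\ge B_0,\qquad\frac D{M^2}=\frac{B_0}{H^2}\le1.
\end{equation}
Our goal is $|S|^2\ll p^\eps\|\alpha\|^2\|\beta\|^2MN\Delta$. Since $\Delta\ge B_0^{-1/2}$, the first term in Proposition \ref{amp} is acceptable.

\subsection{Completion of the sum}\label{compl}
Fix $d\le8D$, $t\in\mathbb R^2$ and $g\le M$. Consider the pairs $m_1,m_2\sim M$ with greatest common divisor $g$. Write $(m_1,m_2)=gx$ with $x$ primitive, and abbreviate $W(x):=W_{d,t}(gx)$. Put
\[ k:=d/(d,g),\qquad B:=L^2/k\ge B_0/8. \]

The condition $d\mid a_1m_1-a_2m_2$ says that $(a_2:a_1)=(x_1:x_2)$ in $\PP^1(\Z/k\Z)$. For $c\in\PP^1(\Z/k\Z)$, let $\cA_c$ be the set of $a\in\cA$ with $(a_2:a_1)=c$. Then $W(x)$ is a sum over $\cA_c$, where $c$ is the class of $x$. By Lemma \ref{prim}, $|\cA_c|\ll B$, and hence $W(x)\ll B$.

We claim that
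\begin{equation}\label{key}
\Big(\sum_x|W(x)|^2\Big)^{1/2}\ll p^\eps MB\Delta\qquad\text{if }p\nmid d.
\end{equation}

Let $E$ be the set of $a\in\cA$ with $a_1-a_2=\sigma d$ in $\ov\F_p$. Write $W=W'+W''$, where $W''$ collects the terms with $a\in E$. Since $2L<p$, we have $|E|\ll L$. Also $k\ll M^2$ by \eqref{par}, so Lemma \ref{prim} gives
\[ \sum_x|W''(x)|^2\ll\frac{M^2}k\sum_c|\cA_c\cap E|^2\ll\frac{M^2}kBL=\frac{M^2B^2}L\le(MB\Delta)^2. \]

For the other part we have $W'(x)=W_c(x_1\ov{x_2})$, where
\[ W_c(s):=\sum_{a\in\cA_c\setminus E}a_1^{it_1}a_2^{it_2}\Phi_{a\ov d}(s). \]
By Lemma \ref{prim} with modulus $kp$, each slope modulo $p$ occurs $O(1+B/p)$ times in $\cA_c$. We can thus split $\cA_c\setminus E$ into $O(1+B/p)$ sets with distinct slopes, each of size $O(b)$, where $b:=\min\{B,p\}$. Note that $b^r\gg p^{1/2}$. Proposition \ref{mom} and Minkowski's inequality give
\[ \sum_{s\in\F_p^\times}|W_c(s)|^{2r}\ll(1+B/p)^{2r}\big(pb^r+p^{1/2}b^{2r}\big)\ll p^{1/2}B^{2r}. \]

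There are $O(kp^\eps)$ classes $c$. Each pair $(c,s)$ comes from $O(1+M^2/(kp))$ vectors $x$, again by Lemma \ref{prim}. Using $k/M^2\ll B_0/H^2$, we get
\[ \sum_x|W'(x)|^{2r}\ll p^\eps\Big(k+\frac{M^2}p\Big)p^{1/2}B^{2r}\ll p^\eps M^2(B\Delta)^{2r}. \]
There are at most $M^2$ vectors $x$, so H\"older's inequality proves \eqref{key}.

\subsection{End of the proof of Theorem \ref{main}}
Let $A_g:=\sum_{g\mid m}|\alpha_m|^2$. By Cauchy--Schwarz and \eqref{key}, the pairs with greatest common divisor $g$ contribute
\[ \ll p^\eps A_gML^2\,\frac{(d,g)}d\,\Delta \]
to $\sum|\alpha_{m_1}\alpha_{m_2}W_{d,t}|$ if $p\nmid d$. If $p\mid d$, the bound $W\ll B$ gives the same estimate without the factor $\Delta$.

Since $g<p$, we have
\[ \sum_{d\le8D}\frac{(d,g)}d\ll p^\eps,\qquad\sum_{d\le8D,\ p\mid d}\frac{(d,g)}d\ll p^{\eps-1},\qquad\sum_gA_g\ll p^\eps\|\alpha\|^2. \]
The second term in Proposition \ref{amp} is therefore $O(p^\eps\|\alpha\|^2\|\beta\|^2MN\Delta)$, as required. \qed

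\subsection{Proof of Theorem \ref{forms}}
We may assume $\kappa<1/2$. Call an irreducible factor of $F$ over $\ov\F_p$ \emph{essential} if its multiplicity is not divisible by $\ord\chi$. Renumber the variables so that some essential factor involves both $x_1$ and $x_2$, and put $y:=(x_3,\dots,x_\nu)$.

Suppose first that no essential factor involving both $x_1$ and $x_2$ involves a third variable. This is automatic if $\nu=2$. Grouping the factors into Galois-stable sets, we can write
\[ F=F_0(x_1,x_2)F_1(x_1,y)F_2(x_2,y)G^{\ord\chi} \]
over $\F_p$, where $F_0$ is made up of the essential factors involving both $x_1$ and $x_2$. The form $G$ vanishes at $O(H^{\nu-1})$ points of the cube. The function $z\mapsto\chi(F_0(1,z))$ is the trace function of a rank one sheaf ramified at a point of $\mathbb G_m$. Applying \eqref{qual} for each $y$ proves the theorem in this case.

From now on, fix an essential factor $P$ involving $x_1$, $x_2$ and a third variable. In particular $\nu\ge3$. Put
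\[ \eta:=\min\{\kappa/20,1/400\},\qquad L:=p^{2\eta},\qquad r:=\lceil1/(2\eta)\rceil. \]
It suffices to treat $x_1\sim M$ and $x_2\sim N$ with $Hp^{-\eta}\le M,N\le H$. Then $p^\eta\le D\le p^{3\eta}$.

Apply Proposition \ref{amp} to $f(m,n)=\chi(F(m,n,y))$ for each $y$, and then apply Cauchy--Schwarz in $y$. Now write $x=(m_1,m_2,y)\in[1,H]^\nu$. We are reduced to proving
\begin{equation}\label{goal}
\sum_{d\le8D}\sup_t\sum_x|W_{d,t}(x)|\ll H^\nu L^2p^{-\delta_1}
\end{equation}
for some $\delta_1=\delta_1(\kappa)>0$.

With $\lambda=a\ov d$, the product of kernels in $W_{d,t}(x)$ is $\chi(F_\lambda(x))\ov{\chi(F_\lambda^*(x))}$, where
\[ F_\lambda:=F(m_1,\lambda_1m_1-\lambda_2m_2,y),\qquad F_\lambda^*:=F(m_2,\lambda_1m_1-\lambda_2m_2,y). \]
This product depends only on the image of $x$ in $\PP^{\nu-1}(\F_p)$. As in \S\ref{compl}, attach to $x$ the modulus $k=d/(d,m_1,m_2)$ and a class $c\in\PP^1(\Z/k\Z)$. Then $W_{d,t}(x)=W_c(x)$, where $W_c$ is the function on $\PP^{\nu-1}(\F_p)$ obtained by summing over $\cA_c$. We have $|\cA_c|\ll B:=L^2/k$ and $B^r\gg p^{\eta r}\ge p^{1/2}$.

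\emph{Moments on a line.}
For two of the parameters $\lambda,\lambda'$, let $G_{\lambda,\lambda'}$ be the product of the distinct irreducible factors of $m_1m_2F_\lambda F^*_\lambda F_{\lambda'}F^*_{\lambda'}$. Let $Q_{\lambda,\lambda'}(u,v)$ be the discriminant of the binary form $G_{\lambda,\lambda'}(s_1u+s_2v)$. It has bounded degree. It is not the zero polynomial, because a general line meets a reduced hypersurface in distinct points.

There are $O(p^{14\eta})$ such polynomials. Call $(u,v)\in\Z^\nu\times\Z^\nu$ \emph{good} if none of them vanishes at $(u,v)$. A good pair spans a line modulo $p$, and we claim that
\begin{equation}\label{line}
\sum_{(s_1:s_2)\in\PP^1(\F_p)}|W_c(s_1u+s_2v)|^{2r}\ll pB^r+p^{1/2}B^{2r}\ll p^{1/2}B^{2r}.
\end{equation}

Expand the power as a sum over tuples $(\lambda^1,\dots,\lambda^{2r})$. Let $P_\lambda$ be the irreducible factor of $F_\lambda$ corresponding to $P$. Suppose that for some $i$,
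\[ P_{\lambda^i}\nmid F^*_{\lambda^i}\prod_{j\ne i}F_{\lambda^j}F^*_{\lambda^j}. \]
On a good line, distinct irreducible factors restrict to squarefree, pairwise coprime binary forms. Outside $O(1)$ points, the summand is therefore a unimodular constant times $\chi$ of a rational function with a zero or pole of order not divisible by $\ord\chi$. By Weil's bound its sum is $O(p^{1/2})$.

For the remaining tuples, Lemma \ref{rigid} confines each $\lambda^i$ to a set of bounded size. This set is either fixed or determined by a single $\lambda^{j(i)}$ with $j(i)\ne i$. The partial map $i\mapsto j(i)$ has at most $r$ cycles. Once one $\lambda^i$ is chosen on each cycle, $O(1)$ tuples remain. There are thus $O(B^r)$ such tuples, and \eqref{line} follows.

\emph{Summation over the lines.}
Apply Lemma \ref{cover} to the polynomials $Q_{\lambda,\lambda'}$. Here $R\ge H^{1/2}\ge p^{1/6}$, so $O(H^\nu p^{-4\eta})$ points of the cube are left uncovered. Discard them, together with the $O(H^\nu p^{-4\eta})$ points whose coordinates have a common divisor larger than $p^{4\eta}$. The discarded points contribute $O(H^\nu p^{-4\eta}DL^2)=O(H^\nu L^2p^{-\eta})$ to \eqref{goal}.

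Each remaining point is $h(s_1u+s_2v)$, where $(u,v)$ is a pair from Lemma \ref{cover}, $1\le h\le p^{4\eta}$, and $(s_1,s_2)$ is primitive with $s_1\ll H/|u|$ and $s_2\ll H/|v|$. By Lemma \ref{prim}, each point of $\PP^1(\F_p)$ comes from $O(1+H^2/(p|u||v|))$ such vectors $(s_1,s_2)$.

Fix $d$, $t$ and $k\mid d$. There are $O(p^{3\eta+\eps})$ classes $c$, and $H^{\nu/(\nu-1)}\ge p^{1/2+\kappa}$. By \eqref{line} and \eqref{mass}, the remaining points with modulus $k$ satisfy
\[ \sum_x|W_{d,t}(x)|^{2r}\ll p^{7\eta+\eps}\cdot H^\nu p^{-1/2-\kappa}\cdot p^{1/2}B^{2r}\ll H^\nu B^{2r}p^{-\kappa/2}. \]
These points number at most $H^\nu(k/d)^2$, since $d/k$ divides $m_1$ and $m_2$. By H\"older's inequality,
\[ \sum_x|W_{d,t}(x)|\ll H^\nu\,\frac kd\,B\,p^{-\kappa/(4r)}=\frac{H^\nu L^2}d\,p^{-\kappa/(4r)}. \]
Summing over $k\mid d$ and $d\le8D$ gives \eqref{goal}. \qed

\section{Lemmas and their proofs}

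\subsection{Amplification}

\begin{proof}[Proof of Proposition \ref{amp}]
Put $S_n:=\sum_m\alpha_mf(m,n)$. The left-hand side is at most $\|\beta\|^2\sum_{n\sim N}|S_n|^2$. Let $\mathcal P$ be the set of primes in $(L,2L]$, so that $|\mathcal P|\gg Lp^{-\eps}$. Then
\[ |\mathcal P|\,S_n=\sum_{b\bmod n}\ \sum_{\substack{a\in\mathcal P,\ m\sim M\\ am\equiv b\bmod n}}\alpha_mf(m,n). \]
Fix a smooth $w\ge0$ that is supported on $[1/4,2]$ and equals $1$ on $[1/2,1]$. Cauchy--Schwarz in $b$ and positivity give
\[ \sum_{n\sim N}|S_n|^2\le\frac N{|\mathcal P|^2}\sum_nw\Big(\frac nN\Big)\sum_{a_1m_1\equiv a_2m_2\bmod n}\alpha_{m_1}\ov{\alpha_{m_2}}f(m_1,n)\ov{f(m_2,n)}. \]

We estimate the multiple sum on the right. By the divisor bound, the terms with $a_1m_1=a_2m_2$ contribute $O(p^\eps NL\|\alpha\|^2)$. The terms with $a_1=a_2$ and $m_1\ne m_2$ contribute $O(p^\eps LM\|\alpha\|^2)$, because $n\mid a_1(m_1-m_2)$. These two bounds give the first term of the proposition.

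The other terms come in complex conjugate pairs. We may therefore keep only those with $a_1m_1-a_2m_2=dn$ and $1\le d\le8D$.

It remains to separate the variables in $w(n/N)$. Put $Y:=D/d\ge1/8$, and define $\xi,\zeta$ by
\[ a_2m_2=LMe^\zeta,\qquad a_1m_1=a_2m_2e^{\xi/Y}. \]
Then $|\zeta|\le1$. If $w_0$ is a fixed smooth function of compact support equal to $1$ on $[-1,1]$, we have
\[ w(n/N)=w_0(\zeta)\,w\big(Ye^\zeta(e^{\xi/Y}-1)\big). \]
On the support of the right-hand side, $0<\xi\le Y(e^{\xi/Y}-1)\ll1$. So, as a function of $(\xi,\zeta)$, it has bounded support and bounded derivatives of each order, uniformly in $Y\ge1/8$. Its Fourier transform therefore has $L^1$-norm $O(1)$.

Fourier inversion now writes $w(n/N)$ as the integral of $(a_1m_1)^{it_1}(a_2m_2)^{it_2}$ against a complex measure of total variation $O(1)$. We take $\mu_d$ to be the absolute value of this measure.
\end{proof}

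\subsection{Primitive vectors in a projective class}

\begin{lemma}\label{prim}
The number of primitive integer vectors in $[-X,X]\times[-Y,Y]$ with a given image in $\PP^1(\Z/k\Z)$ is $O(1+XY/k)$.
\end{lemma}
\begin{proof}
Order by argument those vectors whose argument lies in $[0,\pi)$. Two consecutive ones have a nonzero determinant divisible by $k$. With the origin they span a triangle of area at least $k/2$. These triangles lie in the rectangle and have disjoint interiors.
\end{proof}

\subsection{Moments of sums of trace functions}

\begin{lemma}\label{wild}
Let $V$ be an irreducible $\ell$-adic representation of the inertia group at $0$. Let $\gamma\in\mathrm{PGL}_2(\F_p)$ fix $0$, with $\gamma'(0)=\rho$. If $\gamma^*V\cong V$, then $\rho^{\Swan V}=1$.
\end{lemma}
\begin{remark}
For dilations this is an observation of Katz \cite[\S4.1]{Ka}. We include the short argument.
\end{remark}
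\begin{proof}
Assume $\rho\ne1$, and let $h$ be its order. Then $\gamma$ has a second fixed point, so in a suitable coordinate it is $x\mapsto\rho x$. It generates the Galois group of the tame cyclic extension $\ov\F_p((x))/\ov\F_p((x^h))$.

An invariant irreducible representation of a normal subgroup with finite cyclic quotient extends to the whole group. Hence $V$ is the pullback of some $V_0$ under $x\mapsto x^h$. Then $\Swan V=h\Swan V_0$, which is divisible by $h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mom}]
Let $\Sigma\subset\PP^1(\ov\F_p)$ be the set of ramified points of $\cF$. Define M\"obius transformations
\[ \varphi_\lambda(s):=\lambda_1-\lambda_2/s,\qquad\psi_\lambda(s):=\lambda_1s-\lambda_2=s\varphi_\lambda(s), \]
and put
\[ Z(\lambda):=\varphi_\lambda^{-1}(\Sigma)\cup\psi_\lambda^{-1}(\Sigma),\qquad z(\lambda):=\psi_\lambda^{-1}(\sigma),\qquad z'(\lambda):=\varphi_\lambda^{-1}(\sigma). \]

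\emph{Step 1: the pair $(z,z')$ determines $\lambda\in\Lambda$.}
If $\sigma=0$, then $z$ is the slope of $\lambda$. If $\sigma\ne0$, then
\[ z\lambda_1-\lambda_2=\sigma,\qquad\lambda_1-\lambda_2/z'=\sigma, \]
where $z\ne\infty$, $z'\ne0$ and $1/\infty=0$. This linear system has a unique solution unless $z=z'$. In that case $\sigma=\psi_\lambda(z)=z\varphi_\lambda(z)=z\sigma$. So $z=1$ and $\lambda_1-\lambda_2=\sigma$, which is excluded.

\emph{Step 2: a criterion for cancellation.}
Expanding the moment gives one complete sum for each tuple $(\lambda^1,\dots,\lambda^{2r})\in\Lambda^{2r}$. We construct a set $Z_0$ of bounded size, independent of the tuple, such that this sum is $O(p^{1/2})$ unless
\begin{equation}\label{bad}
z(\lambda^i),\,z'(\lambda^i)\in Z_0\cup\bigcup_{j\ne i}Z(\lambda^j)\qquad\text{for every }i.
\end{equation}

Fix $i$ and write $\lambda=\lambda^i$. After complex conjugation, we may assume that the $i$th factor is $\Phi_\lambda$. Let $U$ be the complement in $\mathbb G_m$ of all the $Z(\lambda^j)$. On $U(\F_p)$ the summand is the trace function of
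\[ \varphi_\lambda^*\cF\otimes\psi_\lambda^*\cF^\vee\otimes\cG. \]
Here $\cG$ comes from the other factors, and it is unramified outside $\bigcup_{j\ne i}Z(\lambda^j)$.

This tensor product is lisse on $U$ and pure of weight $0$, and its conductor is bounded. By the Grothendieck--Ogg--Shafarevich formula and Deligne's theorem \cite[3.3.1]{De}, the sum is $O(p^{1/2})$ unless $H^2_c\ne0$.

Suppose that $H_c^2\ne0$. Then the tensor product has a nonzero linear form invariant under the geometric fundamental group of $U$. Since $\cF$ is irreducible, this form gives a surjection and an injection
\begin{equation}\label{maps}
\varphi_\lambda^*\cF\otimes\cG\twoheadrightarrow\psi_\lambda^*\cF,\qquad\varphi_\lambda^*\cF\hookrightarrow\psi_\lambda^*\cF\otimes\cG^\vee.
\end{equation}

If $\sigma\ne0$, let $Z_0$ consist of $0$, $\infty$ and the points $(\sigma/\tau)^{\pm1}$ with $\tau\in\Sigma\cap\ov\F_p^\times$. Suppose $z\notin Z_0$. Then $\varphi_\lambda(z)=\sigma/z\notin\Sigma$, so $\varphi_\lambda^*\cF$ is unramified at $z$, whereas $\psi_\lambda^*\cF$ is ramified there. The surjection in \eqref{maps} forces $\cG$ to be ramified at $z$. In the same way, if $z'\notin Z_0$ then $\psi_\lambda(z')=\sigma z'\notin\Sigma$, and the injection forces $\cG$ to be ramified at $z'$. This proves \eqref{bad}.

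If $\sigma=0$, then $z=z'\in\F_p^\times$. Suppose that $\cG$ is unramified at $z$. By \eqref{maps}, each irreducible constituent of $\varphi_\lambda^*\cF$ under the inertia group at $z$ occurs in $\psi_\lambda^*\cF$. The map $\gamma:=\varphi_\lambda\circ\psi_\lambda^{-1}$ fixes $0$ and has $\gamma'(0)=1/z$. It follows that $\gamma^*$ permutes the isomorphism classes of the irreducible constituents of $\cF$ at $0$.

One such constituent $V$ has $\Swan V\ge1$. It is fixed by $\gamma^j$ for some $j\ge1$ not exceeding the rank of $\cF$. Lemma \ref{wild} gives $z^{j\Swan V}=1$. Thus \eqref{bad} holds if we take for $Z_0$ the roots of unity of order at most the square of the conductor.

\emph{Step 3: only $O(|\Lambda|^r)$ tuples satisfy \eqref{bad}.}
We use Shearer's inequality \cite{CGFS} in the following form. Let $T$ be a finite set of vectors with coordinates indexed by $\mathcal C$. Suppose that each element of $\mathcal C$ lies in at least two of the subsets $\mathcal C_1,\dots,\mathcal C_{2r}$. Then $|T|^2\le\prod_i|T_i|$, where $T_i$ is the projection of $T$ to $\mathcal C_i$.

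Regard the expressions $\varphi_{\lambda^i}^{-1}(\tau)$ and $\psi_{\lambda^i}^{-1}(\tau)$, for $\tau\in\Sigma$, as labelled slots of index $i$. A tuple partitions the slots into blocks of equal value. Define its \emph{type} to be this partition, together with the values of those blocks whose value lies in $Z_0$. There are $O(1)$ types.

Consider the tuples of one type that satisfy \eqref{bad}. Let $\mathcal C$ be the set of blocks that have value outside $Z_0$ and contain some $z(\lambda^i)$ or $z'(\lambda^i)$. By Step 1, a tuple is determined by its vector of values on $\mathcal C$. Let $T$ be the set of these vectors.

Let $\mathcal C_i$ be the set of blocks in $\mathcal C$ that contain a slot of index $i$. By \eqref{bad}, each block in $\mathcal C$ lies in at least two of the $\mathcal C_i$. The values on $\mathcal C_i$ are determined by $\lambda^i$, so $|T_i|\le|\Lambda|$. Hence $|T|\le|\Lambda|^r$.

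Bounding the complete sum by $O(p)$ for these tuples, and by $O(p^{1/2})$ for all others, proves the proposition.
\end{proof}

\subsection{Linear substitutions in an irreducible form}

\begin{lemma}\label{rigid}
Let $p>e$, and let $F$ be a nonzero form of degree at most $e$. Let $P$ be an irreducible factor of $F$ over $\ov\F_p$ that involves $x_1$, $x_2$ and a third variable. For $\lambda\in(\F_p^\times)^2$, define $F_\lambda$, $F^*_\lambda$ and $P_\lambda$ as in \S2.4. Then:
\begin{enumerate}
\item for each $\lambda'$, only $O_e(1)$ values of $\lambda$ satisfy $P_\lambda\mid F_{\lambda'}F^*_{\lambda'}$;
\item only $O_e(1)$ values of $\lambda$ satisfy $P_\lambda\mid F^*_\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma$ be the group of substitutions $x_2\mapsto\rho x_2+bx_1$, with $\rho\ne0$, that preserve $P$ up to a scalar. We first show that $|\Gamma|\le e$.

An element with $\rho=1$ and $b\ne0$ would have order $p$, so it would fix $P$ exactly. Then $P(x_1,x_2+jbx_1,y)-P$ would vanish for all $j\in\F_p$. Having degree less than $p$ in $j$, it would vanish identically. This is impossible, as $P$ involves $x_2$.

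So $\rho$ embeds $\Gamma$ in $\ov\F_p^\times$, and $\Gamma$ is abelian. After replacing $x_2$ by a suitable $x_2+b_0x_1$, the group acts by $x_2\mapsto\rho x_2$. Since $P$ is irreducible and involves a third variable, it is not divisible by the new $x_2$. It therefore contains a monomial free of $x_2$, and also one of some degree $j$ in $x_2$ with $1\le j\le e$. Hence $\rho^j=1$, and $|\Gamma|\le e$.

Consequently, at most $e$ such substitutions carry $P$ to a scalar multiple of any given form. Applying this to the irreducible factors of $F_{\lambda'}F^*_{\lambda'}$ proves (1).

For (2), use the coordinates $(m_2,n,y)$, where $n=\lambda_1m_1-\lambda_2m_2$. The condition becomes
\[ P\big((\lambda_2m_2+n)/\lambda_1,\,n,\,y\big)\mid F(m_2,n,y). \]
The same argument applies with the first two variables exchanged.
\end{proof}

\subsection{Covering a cube by plane lattices}

\begin{lemma}\label{cover}
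Let $\nu\ge3$, $1\le H<p$ and $R:=H^{(\nu-2)/(\nu-1)}$. Let $Q_1,\dots,Q_J$, with $J\ge1$, be nonzero polynomials of bounded degree over $\ov\F_p$ in $2\nu$ variables. There is a set of pairs $(u,v)\in\Z^\nu\times\Z^\nu$, at which no $Q_j$ vanishes, with the following two properties. All but $O(p^\eps JH^\nu R^{-1/3})$ integer points of $[1,H]^\nu$ can be written as $s_1u+s_2v$ for one of these pairs, with integers $s_1\ll H/|u|$ and $s_2\ll H/|v|$. Moreover,
\begin{equation}\label{mass}
\sum_{(u,v)}\Big(1+\frac{H^2}{p|u||v|}\Big)\ll p^\eps H^\nu\Big(H^{-\nu/(\nu-1)}+\frac1p\Big).
\end{equation}
\end{lemma}
\begin{remark}
We use the Schwartz--Zippel bound for boxes with unequal sides \cite[Lemma 1.7]{Xu}. It says that a nonzero polynomial of degree $e$ vanishes on a proportion at most $e/\min_i|B_i|$ of a product $\prod_iB_i$ of subsets of a finite field.
\end{remark}
\begin{proof}
Let $x$ be a point of the cube, and let $x_0$ be the primitive vector in its direction. The projection of $\Z^\nu$ to $x_0^\perp$ is a lattice of covolume $1/|x_0|$. By Minkowski's theorem it has a nonzero vector of length $O(|x_0|^{-1/(\nu-1)})$. Hence $x$ lies in a rank two sublattice of $\Z^\nu$ of covolume $O(R)$.

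A reduced basis of this sublattice satisfies
\begin{equation}\label{red}
0<|u|\le|v|,\qquad|\langle u,v\rangle|\le|u|^2/2,\qquad|u||v|\ll R.
\end{equation}
For such a basis, any point $s_1u+s_2v$ of the cube has $s_1\ll H/|u|$ and $s_2\ll H/|v|$. As $|v|\ll H$, there are $O(H^2/(|u||v|))$ such points.

We take all pairs satisfying \eqref{red} for which $|u|>R^{1/3}$ and no $Q_j$ vanishes. Split the pairs \eqref{red} into $O(p^\eps)$ dyadic ranges $|u|\sim U$, $|v|\sim V$. Each range holds $O((UV)^\nu)$ pairs, so it contributes $O(R^\nu+H^2R^{\nu-1}/p)$ to \eqref{mass}. Since $H^2R^{\nu-1}=H^\nu$ and $R^\nu=H^{\nu-\nu/(\nu-1)}$, this proves \eqref{mass}.

It remains to count the points covered by the omitted pairs. For given $u$, the vector $v$ lies in a slab of width $|u|$, so a range holds $O(U^{\nu+1}V^{\nu-1})$ pairs. If $U\ll R^{1/3}$, the number of points they cover is
\[ \ll H^2U^\nu V^{\nu-2}\ll H^\nu U^2/R\ll H^\nu R^{-1/3}. \]
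If $U\gg R^{1/3}$, then since $U\ll V\ll p$, each $Q_j$ vanishes at $O(U^{\nu-1}V^\nu)$ pairs of the range. These cover $O(H^2(UV)^{\nu-1}/U)=O(H^\nu R^{-1/3})$ points.
\end{proof}

\end{document}
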